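\documentclass{amsart}

\usepackage[colorlinks=true, urlcolor=black, citecolor=black, linkcolor=black]{hyperref}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ass}{Assumption}

\newcommand{\sr}{\mathsf{s}}
\newcommand{\rg}{\mathsf{r}}
\newcommand{\wt}{\widetilde}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\title[Non-Uniqueness of Cartan Subalgebras]{Non-Uniqueness of Cartan Subalgebras in Separable C*-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A separable C*-algebra with one Cartan subalgebra has continuum many, with pairwise non-homeomorphic spectra, unless it has an essential ideal of type I. Consequently:
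\begin{itemize}
\item no simple separable C*-algebra has a unique Cartan subalgebra, apart from the algebras of compact operators; and
\item no minimal topologically free action of a countably infinite group on a compact metrisable space is determined by its reduced crossed product.
\end{itemize}
We also show that every non-AF principal groupoid on the Cantor set shares its reduced C*-algebra with continuum many others. The proofs use neither amenability nor classification. They alter the groupoid along a single orbit and then undo the alteration with almost central unitaries.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The work of Kumjian and Renault \cite{Kum,Ren} recovers an effective \'etale groupoid $G$ from $C^*_r(G)$ together with the Cartan subalgebra $C_0(G^0)$. Bice and Clark \cite{BC} showed that most of this structure is redundant: the product and the diagonal already suffice. One would like to know for which $G$ the diagonal is redundant too. In other words, when does a C*-algebra have a unique Cartan subalgebra, up to automorphism?

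In neighbouring settings the diagonal often is redundant. For $p\neq2$, it can be read off from the norm of the reduced $L^p$-algebra \cite{CGT}, and a graded Leavitt path algebra remembers its shift of finite type \cite{BD}. Above all, Ozawa and Popa \cite{OP} found II$_1$ factors with a unique Cartan subalgebra up to unitary conjugacy, and Popa and Vaes \cite{PV} proved this uniqueness for every free ergodic probability measure preserving action of a non-abelian free group. There are even actions which are completely determined by their factors \cite{Ioa}.

The uniqueness problem for C*-algebras was taken up by Li and Renault \cite{LR}. Uniqueness is known to fail widely among the algebras within reach of the classification programme (see \cite{LR,Li,KW}). On the other hand, certain crossed products have distinguished Cartan subalgebras \cite{LR}, and there are uniqueness theorems, within a natural class, for the non-separable uniform Roe algebras \cite{WW}. To our knowledge, it has remained open whether any non-elementary simple separable C*-algebra has a unique Cartan subalgebra. Crossed products by free groups and by property (T) groups are the obvious candidates. We show that there are no examples at all.

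\begin{thm}\label{Main}
Let $A$ be a separable C*-algebra with no essential ideal of type I. If $A$ has a Cartan subalgebra then it has continuum many whose spectra are pairwise non-homeomorphic.
\end{thm}

Some hypothesis is needed, since commutative algebras and algebras of compact operators do have unique Cartan subalgebras. One might hope to rescue uniqueness by only comparing principal groupoids on the Cantor set. Theorem \ref{Ample} shows that this also fails, for every such groupoid which is not AF.

\subsection{Outline}

Section \ref{Notation} fixes our conventions and extracts a recurrent orbit with trivial isotropy from the hypothesis of Theorem \ref{Main}.

The main tool is Theorem \ref{Absorb} in Section \ref{Absorption}. Suppose we adjoin to a groupoid C*-algebra some operators which are singular at one point of an orbit. If the singularity can be removed by unitaries living arbitrarily close to that point, then the enlarged algebra is isomorphic to the original one.

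In Section \ref{Blowups} we replace each point of an orbit with a compact space $F$. Section \ref{Contractible} shows that this leaves the C*-algebra unchanged when $F$ is contractible. Section \ref{Spirals} provides continuum many contractible spaces, only countably many of which can be retracts of any given unit space. These pieces are assembled in Section \ref{Cartan}. The last section treats ample groupoids, where we split one orbit in two and join one of the halves to another orbit.

\section{Notation}\label{Notation}

All groupoids are second countable, locally compact, Hausdorff and \'etale. We write $X=G^0$ for the unit space of $G$, and $\sr$ and $\rg$ for the source and range maps. For $x\in X$, let $G_x=\sr^{-1}(x)$ and let $[x]=\rg(G_x)$ be the orbit of $x$. We call $x$ \emph{free} or \emph{recurrent} when, respectively,
\begin{gather*}
\tag{Free}G_x\cap\rg^{-1}(x)=\{x\},\\
\tag{Recurrent}x\in\overline{[x]\setminus\{x\}}.
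\end{gather*}
The free units form a $G_\delta$. The groupoid is \emph{effective} if they are dense, \emph{principal} if all units are free, and \emph{minimal} if all orbits are dense.

We describe a twist over $G$ by its Fell line bundle $L$. The compactly supported continuous sections form a dense *-subalgebra $C_c(G,L)$ of $C^*_r(G,L)$. A \emph{Cartan subalgebra} of a C*-algebra is a regular maximal abelian *-subalgebra which contains an approximate unit and is the range of a faithful conditional expectation. By \cite[Theorems 5.2 and 5.9]{Ren}, the Cartan inclusions with separable ambient algebra are, up to isomorphism, precisely the inclusions
\begin{equation}\label{Renault}
C_0(X)\subseteq C^*_r(G,L),\qquad\text{where $G$ is effective}.
\end{equation}
Moreover, the inclusion determines $G$.

If $X_0\subseteq X$ is dense and invariant then $C^*_r(G,L)$ acts by convolution on
\[H=\bigoplus_{x\in X_0}\ell^2(G_x,L).\]
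This action is faithful, because the expectation onto $C_0(X)$ is faithful. Any bounded function $\varphi$ on $X_0$ acts on $H$ too, as multiplication by $\varphi\circ\rg$. In particular, each $W\subseteq X$ gives a projection $1_W$.

\begin{prp}\label{Recurrence}
If $G$ is effective and no free unit is recurrent then $A=C^*_r(G,L)$ has an essential ideal of type I.
\end{prp}

\begin{proof}
Call an open set $U\subseteq X$ trivial if every arrow with source and range in $U$ is a unit. Let $O\subseteq X$ be non-empty and open, with countable basis $(U_n)$. The set
\[M_n=U_n\setminus\sr(\rg^{-1}(U_n)\setminus X)\]
is closed in $U_n$, and every free unit in $O$ lies in some $M_n$. By the Baire category theorem, some $M_n$ has non-empty interior, and this interior is trivial. Thus the trivial sets have dense union.

For trivial $U$, the commutative algebra $C_0(U)$ is hereditary in $A$. So the ideal $J$ generated by all these algebras is of type I (see \cite[\S6.1]{Ped}). If $aJ=0$ then $a$, viewed as a continuous section of $L$, vanishes on a dense subset of $G$. Hence $J$ is essential.
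\end{proof}

\section{Absorption}\label{Absorption}

\begin{ass}\label{Standing}\
\begin{enumerate}
\item $G$ is effective, $L$ is a Fell line bundle over $G$ and $A=C^*_r(G,L)$.
\item $x_0$ is a free unit which is not isolated in $X$, and $Z=[x_0]$.
\item $A$ acts on $H$ as above, for some dense invariant $X_0\subseteq X\setminus Z$.
\end{enumerate}
\end{ass}

As $Z$ is meagre, we can always take $X_0=X\setminus Z$.

For $z\in Z$, let $g_z$ be the unique arrow from $x_0$ to $z$. Choose an open bisection $B_z\ni g_z$ and a section $n_z\in C_c(B_z,L)$ with $|n_z|=1$ near $g_z$. For $z=x_0$, we take $B_z=X$ and $n_z=1$ near $x_0$. Let $\alpha_z:\sr(B_z)\to\rg(B_z)$ be the homeomorphism given by $B_z$.

Given a finite $E\subseteq Z$ containing $x_0$, call an open neighbourhood $W$ of $x_0$ \emph{$E$-small} if $n_{x_0}$ and all $n_z^*n_z$ with $z\in E$ equal $1$ on $W$, and the sets $\alpha_z(W)$ with $z\in E$ are disjoint. All sufficiently small $W$ are $E$-small. In this case the operators $n_z1_W$ are partial isometries with initial projection $1_W$ and orthogonal ranges, so
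\begin{equation}\label{Psi}
\Psi(m)=\sum_{y,z\in E}n_ym_{yz}n_z^*
\end{equation}
defines a *-homomorphism on the $E\times E$ matrices over $1_W\mathcal{B}(H)1_W$.

\begin{dfn}
We call $b\in\mathcal{B}(H)$ \emph{tame along} $Y\subseteq Z$ if there is a bounded operator $\hat b$ on $\ell^2(Y)$, with finitely many non-zero entries in each row and column, such that
\[\tag{Tame}\Big\|\Big(bn_z-\sum_{y\in Y}\hat b_{yz}n_y\Big)1_W\Big\|\to0\quad\text{and}\quad\Big\|1_W\Big(n_z^*b-\sum_{y\in Y}\hat b_{zy}n_y^*\Big)\Big\|\to0,\]
for each $z\in Y$, as $W$ decreases through the neighbourhoods of $x_0$.
\end{dfn}

Note that tameness passes to adjoints.

\begin{prp}\label{TameExamples}
Every $a\in C_c(G,L)$ is tame along $Z$. Every bounded continuous function $\varphi$ on $X\setminus\{x_0\}$ is tame along $Z\setminus\{x_0\}$.
\end{prp}

\begin{proof}
The restrictions of the $n_z$ to $G_{x_0}$ form an orthonormal basis of $\ell^2(G_{x_0},L)$. Let $\hat a$ be the matrix of convolution by $a$ in this basis. Its rows and columns are finitely supported, as $a$ has compact support. The section $d=an_z-\sum_y\hat a_{yz}n_y$ vanishes on $G_{x_0}$. By a partition of unity, $d$ is a finite sum of sections $d_i$ which are compactly supported in bisections and vanish on $G_{x_0}$. Each $d_i^*d_i$ is a continuous function on $X$ vanishing at $x_0$, so $\|d_i1_W\|\to0$. This gives the first limit, and the second is the first applied to $a^*$. For $\varphi$, take the diagonal matrix with entries $\varphi(z)$.
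\end{proof}

The next lemma spreads a unitary near $x_0$ along the orbit, so as to make it almost central in $A$ without changing what it does to the singular operators.

\begin{lm}\label{Spread}
Let $P\subseteq C_c(G,L)$ be finite, let $Q$ be a finite set of operators which are tame along $Z\setminus\{x_0\}$, and let $\varepsilon>0$. There are an open neighbourhood $W$ of $x_0$ and a finitely supported $k:Z\to[0,1]$ with the following property. For every self-adjoint $c\in1_W\mathcal{B}(H)1_W$ with $\|c\|\leq\pi$, the unitary
\[u=\exp\Big(i\sum_{z\in Z}k(z)n_zcn_z^*\Big)\]
satisfies $\|uau^*-a\|<\varepsilon$ and $\|ubu^*-e^{ic}be^{-ic}\|<\varepsilon$, for all $a\in P$ and $b\in Q$.
\end{lm}

\begin{proof}
Let $\delta=\varepsilon/7$. For $b\in P$ let $Y=Z$, and for $b\in Q$ let $Y=Z\setminus\{x_0\}$. In the latter case, extend $\hat b$ by zero to $\ell^2(Z)$. Exhaust $Z$ by finite sets $E_n\ni x_0$. The commutators $[\hat b,1_{E_n}]$ converge weakly to $0$ in the Banach space of compact operators. By Mazur's theorem, some convex combination $k$ of the $1_{E_n}$ satisfies $\|[\hat b,k]\|<\delta$ for all the $b$ under consideration. Note that $k(x_0)=1$.

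Choose a finite set $E$ containing the support of $k$, such that all the matrices $\hat bk$ and $k\hat b$ are supported in $E\times E$. For $c$ as in the statement, put $c_Y=\sum_{z\in Y}k(z)n_zcn_z^*$. By tameness, there is an $E$-small $W$, not depending on $c$, such that
\[\Big\|[b,c_Y]-\sum_{y,z\in E}\hat b_{yz}(k(z)-k(y))\,n_ycn_z^*\Big\|\leq\delta\|c\|.\]
The sum here is $\Psi([\hat b,k]\otimes c)$, so $\|[b,c_Y]\|\leq2\pi\delta<\varepsilon$ and hence $\|[b,e^{ic_Y}]\|<\varepsilon$. As $u=e^{ic_Z}$, this proves the claim for $P$. The operators $c$ and $c'=c_{Z\setminus\{x_0\}}$ are orthogonal and add up to $c_Z$. Thus $u=e^{ic}e^{ic'}$, which proves the claim for $Q$.
\end{proof}

\begin{rmk}
Tapering a unitary along an orbit is Berg's technique \cite{Ber}, and the choice of $k$ is Arveson's construction of quasicentral approximate units \cite{Arv}. Almost central unitaries attached to an irreducible representation of an arbitrary separable C*-algebra were used by Kishimoto, Ozawa and Sakai \cite{KOS}. No F\o lner sets are needed, as the commutators are only measured in operator norm.
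\end{rmk}

For a norm-separable set $S=S^*\subseteq\mathcal{B}(H)$, let $A[S]$ be the closed span of the words
\begin{equation}\label{Words}
a_0b_1a_1\cdots b_la_l,\qquad\text{where }l\geq0,\ a_i\in C_c(G,L)\text{ and }b_i\in S.
\end{equation}
This is a separable C*-algebra containing $A$. We regard the multiplier algebra $M(A)$ as a subalgebra of $\mathcal{B}(H)$.

\begin{dfn}
We call $S$ \emph{removable} if its elements are tame along $Z\setminus\{x_0\}$ and, for every finite $Q\subseteq S$, $\varepsilon>0$ and open $W\ni x_0$, there is a self-adjoint $c\in A[S]$ with
\[\tag{Removable}c=1_Wc1_W,\quad\|c\|\leq\pi\quad\text{and}\quad\dist(e^{ic}be^{-ic},M(A))<\varepsilon\text{ for all }b\in Q.\]
\end{dfn}

\begin{thm}\label{Absorb}
If $S$ is removable then $A[S]\cong A$.
\end{thm}

\begin{proof}
We first claim that, for all finite $P\subseteq A$, finite $R\subseteq A[S]$ and $\varepsilon>0$, there is a unitary $u\in A[S]+\mathbb{C}1$ with
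\begin{equation}\label{Shrink}
\|uau^*-a\|<\varepsilon\quad(a\in P)\qquad\text{and}\qquad\dist(udu^*,A)<\varepsilon\quad(d\in R).
\end{equation}
We may assume that $P\subseteq C_c(G,L)$, that $R$ consists of words \eqref{Words}, and that $P$ contains all their letters $a_i$. Let $Q$ be the set of their letters $b_i$. Given $\delta>0$, apply Lemma \ref{Spread} to $(P,Q,\delta)$ to get $W$ and $k$, and then removability to $(Q,\delta,W)$ to get $c$. The resulting $u$ lies in $A[S]+\mathbb{C}1$. Conjugation by $u$ moves each $a_i$ by less than $\delta$, and takes each $b_i$ to within $2\delta$ of some $m_i\in M(A)$. As $a_0m_1a_1\cdots m_la_l\in A$, the claim follows on taking $\delta$ small.

What remains is Elliott's one-sided intertwining (cf.\ \cite[Proposition 2.3.5]{Ror}). Let $(a_j)$ and $(d_j)$ be dense sequences in $A$ and $A[S]$. By \eqref{Shrink}, we can recursively choose unitaries $u_n$ and elements $a_{j,n}\in A$, for $j\leq n$, such that $w_n=u_n\cdots u_1$ satisfies
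\[\|w_nd_jw_n^*-a_{j,n}\|<2^{-n},\]
and such that $u_n$ commutes to within $2^{-n}$ with $a_1,\dots,a_n$ and with all $a_{j,l}$ for $l<n$. Then $\phi(a)=\lim_nw_n^*aw_n$ exists for all $a\in A$ and defines an isometric *-homomorphism $\phi:A\to A[S]$. It is surjective, because $\|\phi(a_{j,n})-d_j\|<2^{1-n}$.
\end{proof}

\section{Blow-Ups}\label{Blowups}

We now enlarge the unit space in the manner of Denjoy and Floyd \cite{Flo}.

\begin{ass}\label{Omega}
$F$ is a compact metrisable space and $\omega:X\setminus\{x_0\}\to F$ is a continuous map such that $\omega(W\setminus\{x_0\})$ is dense in $F$, for every neighbourhood $W$ of $x_0$.
\end{ass}

Define the set
\[\wt X=(X\setminus Z)\sqcup(Z\times F)\]
and let $p:\wt X\to X$ be the obvious projection. The groupoid $G$ acts on $\wt X$, with anchor map $p$, by $g\cdot\sr(g)=\rg(g)$ and $g\cdot(\sr(g),t)=(\rg(g),t)$. In particular, each open bisection $B$ gives a map $\zeta\mapsto B\cdot\zeta$ on $p^{-1}(\sr(B))$. Define $\wt\omega:\wt X\to F$ by
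\[\wt\omega(x_0,t)=t\qquad\text{and}\qquad\wt\omega(\zeta)=\omega(p(\zeta))\quad\text{if }p(\zeta)\neq x_0.\]
Give $\wt X$ the coarsest topology for which $p$ and all the maps $\zeta\mapsto\wt\omega(B\cdot\zeta)$ are continuous. Then open bisections act by homeomorphisms, so the action is continuous.

\begin{prp}\label{Topology}
The space $\wt X$ is second countable, locally compact and Hausdorff, and $p$ is proper. Moreover,
\begin{enumerate}
\item $t\mapsto(x_0,t)$ is a continuous right inverse of $\wt\omega$; and
\item a set $Y\subseteq\wt X$ is dense whenever $p(Y)$ is dense in $X$.
\end{enumerate}
\end{prp}

\begin{proof}
If $B$ takes $x$ to a unit other than $x_0$ then, over a neighbourhood of $x$, the map $\zeta\mapsto\wt\omega(B\cdot\zeta)$ is a continuous function of $p(\zeta)$. If $B$ takes $x$ to $x_0$ then $x\in Z$ and, as $x_0$ is free, $B$ agrees with $B_x^{-1}$ near $x$. Consequently, a point $x\in X\setminus Z$ has a neighbourhood basis of sets $p^{-1}(U)$, while $(z,t)$ has a neighbourhood basis of sets
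\begin{equation}\label{Basic}
B_z\cdot\big(p^{-1}(W)\cap\wt\omega^{-1}(N)\big),
\end{equation}
where $W\subseteq\sr(B_z)$ and $N\subseteq F$ are open neighbourhoods of $x_0$ and $t$. It follows that $\wt X$ is second countable and Hausdorff, and that (1) holds. As $F$ is compact, any net whose image under $p$ converges has a convergent subnet. So $p$ is proper and $\wt X$ is locally compact.

By Assumption \ref{Omega}, the open set $U=\alpha_z(W\cap\omega^{-1}(N))$ is non-empty, and \eqref{Basic} contains $p^{-1}(U)$. Thus every non-empty open subset of $\wt X$ contains the preimage of a non-empty open subset of $X$, which proves (2).
\end{proof}

We call the transformation groupoid $\wt G=G\ltimes\wt X$ the \emph{blow-up} of $G$, and we let $\wt L$ be the pull-back of $L$ to $\wt G$. The isotropy of $\wt G$ at $\zeta$ is that of $G$ at $p(\zeta)$. So, by (2), $\wt G$ is effective, and it is principal or minimal whenever $G$ is.

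Also by (2), $X_0$ is dense in $\wt X$. Since $\wt G_x=G_x$ for $x\in X_0$, the algebra $C^*_r(\wt G,\wt L)$ acts faithfully on the same Hilbert space $H$ as $A$. Let
\[S_\omega=\{f\circ\omega:f\in C(F)\}\subseteq\mathcal{B}(H).\]

\begin{prp}\label{Generated}
$C^*_r(\wt G,\wt L)=A[S_\omega]$.
\end{prp}

\begin{proof}
As $p$ is proper, each element of $C_c(G,L)$ pulls back to an element of $C_c(\wt G,\wt L)$ which gives the same operator on $H$. Likewise $f\circ\omega$ is the operator given by $f\circ\wt\omega\in C_b(\wt X)$. So all the words \eqref{Words} lie in $C_c(\wt G,\wt L)$.

Conversely, $C_0(X)$ and the functions $n_z(f\circ\wt\omega)n_z^*$ separate the points of $\wt X$ and have no common zero. By the Stone--Weierstrass theorem, $C_0(\wt X)\subseteq A[S_\omega]$. A partition of unity on $G$, subordinate to bisections over which $L$ is trivial, shows that $C_c(\wt G,\wt L)$ is spanned by $C_c(G,L)C_c(\wt X)$.
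\end{proof}

\section{Contractible Fibres}\label{Contractible}

To remove $S_\omega$, we hide a variable point of $F$ among many fixed ones. The following is an elementary case of the homotopy argument behind stable uniqueness theorems such as those in \cite{Dad}.

\begin{lm}\label{Swindle}
Suppose $F$ contracts to a point $o$, and let $T\subseteq F$ be dense. For every finite $Q\subseteq C(F)$ and $\varepsilon>0$, there are $t_1,\dots,t_N\in T$ and a continuous self-adjoint $\beta:F\to M_{N+1}(\mathbb{C})$ with $\|\beta\|\leq\pi$ such that
\[\|e^{i\beta(t)}\sigma_t(f)e^{-i\beta(t)}-\sigma_o(f)\|\leq\varepsilon\qquad(t\in F,\ f\in Q),\]
where $\sigma_t(f)=\diag(f(t),f(t_1),\dots,f(t_N))$.
\end{lm}

\begin{proof}
We may assume that $Q$ is closed under conjugation. Let $\delta=\varepsilon/5$. Sampling a contraction gives continuous maps $h_0,\dots,h_m:F\to F$, where $h_0$ is the identity and $h_m$ has constant value $o$, with $\|f\circ h_l-f\circ h_{l-1}\|\leq\delta$ for $f\in Q$. Choose a partition of unity $\rho_1,\dots,\rho_q$ on $F$ and $s_1,\dots,s_q\in T$ such that $|f(t)-f(s_j)|\leq\delta$ whenever $f\in Q$ and $\rho_j(t)\neq0$. Let $t_1,\dots,t_N$ be the list $s_1,\dots,s_q$ repeated $m$ times, so that $\mathbb{C}^{N+1}=\mathbb{C}\oplus(\mathbb{C}^q)^m$.

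Let $e_0,\dots,e_m$ be the standard basis of $\mathbb{C}^{m+1}$. Define an isometry $V=V(t):\mathbb{C}^{m+1}\to\mathbb{C}^{N+1}$, continuous in $t$, by sending $e_0$ to the first basis vector and $e_l$, for $l\geq1$, to the vector $(\rho_j(h_l(t))^{1/2})_j$ in the $l$th copy of $\mathbb{C}^q$. Let $C$ be the cyclic shift $e_0\mapsto e_1\mapsto\dots\mapsto e_m\mapsto e_0$. Write $C=e^{i\gamma}$ with $\gamma$ self-adjoint and $\|\gamma\|\leq\pi$, and put $\beta(t)=V\gamma V^*$. Thus
\[U=e^{i\beta(t)}=VCV^*+(1-VV^*).\]

Fix $t\in F$ and $f\in Q$. Let $\lambda_l=f(h_l(t))$, $\Lambda=\diag(\lambda_0,\lambda_1,\dots,\lambda_m)$ and $\Lambda'=\diag(\lambda_m,\lambda_1,\dots,\lambda_m)$. Then
\[\|\sigma_t(f)V-V\Lambda\|\leq\delta,\qquad\|C\Lambda-\Lambda'C\|\leq\delta,\qquad\|\sigma_o(f)V-V\Lambda'\|\leq\delta,\]
since in each case the columns are orthogonal and have norm at most $\delta$. So $D=U\sigma_t(f)-\sigma_o(f)U$ satisfies $\|DV\|\leq3\delta$. On the range of $1-VV^*$, the unitary $U$ is the identity and $\sigma_t(f)$ agrees with $\sigma_o(f)$. Hence
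\[D(1-VV^*)=V(C-1)V^*\sigma_t(f)(1-VV^*).\]
This has norm at most $2\delta$, by the first estimate applied to $\bar f$. Thus $\|D\|\leq5\delta$.
\end{proof}

\begin{thm}\label{BlowupTheorem}
If $x_0$ is recurrent and $F$ is any contractible compact metrisable space then there is a map $\omega$ satisfying Assumption \ref{Omega} such that
\[C^*_r(\wt G,\wt L)\cong C^*_r(G,L).\]
\end{thm}

\begin{proof}
Fix a metric $d$ on $X$ and a countable dense $T\subseteq F$. By recurrence, there are $y_n\in Z$ such that $r_n=d(y_n,x_0)$ decreases strictly to $0$. As $F$ is path connected, there is a continuous $\kappa:(0,\infty)\to F$ such that the sequence $(\kappa(r_n))$ visits each point of $T$ infinitely often. Put $\omega(x)=\kappa(d(x,x_0))$. Then Assumption \ref{Omega} holds. By Proposition \ref{Generated} and Theorem \ref{Absorb}, it suffices to show that $S_\omega$ is removable. Tameness was noted in Proposition \ref{TameExamples}.

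Take a finite $Q\subseteq C(F)$, $\varepsilon>0$ and an open $W\ni x_0$. Let $t_1,\dots,t_N$ and $\beta$ be as in Lemma \ref{Swindle}. Choose distinct $z_1,\dots,z_N\in W\cap Z\setminus\{x_0\}$ with $\omega(z_j)=t_j$, and let $z_0=x_0$, $\alpha_j=\alpha_{z_j}$ and $E=\{z_0,\dots,z_N\}$. Choose an $E$-small $U$ such that $\alpha_j(U)\subseteq W$ for all $j$ and
\begin{equation}\label{Close}
|f(\omega(\alpha_j(x)))-f(t_j)|\leq\varepsilon\qquad(x\in U,\ f\in Q,\ j\geq1).
\end{equation}
Let $\Psi$ be the *-homomorphism \eqref{Psi} associated to $E$ and $U$. As $x_0\notin X_0$, we can apply $\Psi$ to any bounded $M_{N+1}(\mathbb{C})$-valued function on $U\setminus\{x_0\}$. For a bounded function $\varphi$ on $X\setminus\{x_0\}$, we have
\[\varphi\Psi(1)=\Psi(\Delta\varphi),\qquad\text{where }\Delta\varphi=\diag(\varphi\circ\alpha_0,\dots,\varphi\circ\alpha_N).\]
Choose $\chi,\psi\in C_c(U)$ with values in $[0,1]$ such that $\psi=1$ near $x_0$ and $\chi\psi=\psi$. Put
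\[c=\Psi(\chi\cdot\beta\circ\omega)\in A[S_\omega].\]
This is self-adjoint, with $c=1_Wc1_W$ and $\|c\|\leq\pi$.

Let $f\in Q$ and $\varphi=f\circ\omega$. Then
\[e^{ic}\varphi e^{-ic}=\varphi+\Psi(m-\Delta\varphi),\qquad\text{where }m=e^{i\chi\cdot\beta\circ\omega}(\Delta\varphi)e^{-i\chi\cdot\beta\circ\omega}.\]
By \eqref{Close}, $\Delta\varphi(x)$ is within $\varepsilon$ of $\sigma_{\omega(x)}(f)$. So $m$ is within $2\varepsilon$ of the constant matrix $\sigma_o(f)$ wherever $\chi=1$. Replacing $m$ with $(1-\psi)m+\psi\sigma_o(f)$, and noting that $\psi\varphi=\Psi(\Delta(\psi\varphi))$, we see that $e^{ic}\varphi e^{-ic}$ is within $2\varepsilon$ of
\[(1-\psi)\varphi+\Psi\big((1-\psi)m+\psi\sigma_o(f)-\Delta((1-\psi)\varphi)\big).\]
Since $1-\psi$ vanishes near $x_0$, the first term lies in $C_b(X)$ and the argument of $\Psi$ extends continuously to $U$. That argument also vanishes outside the support of $\chi$, so the second term lies in $A$. Thus $\dist(e^{ic}\varphi e^{-ic},M(A))\leq2\varepsilon$, as required.
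\end{proof}

\begin{rmk}
Extensions of minimal homeomorphisms of the Cantor set with cubes as fibres, and their crossed products, were studied by Deeley, Putnam and Strung \cite{DPS}. In that setting one can appeal to the classification of simple nuclear C*-algebras. For non-nuclear algebras, another absorption phenomenon, concerning acyclic groups and infinite reduced free products, is used in \cite{CHS} to produce torsion-free groups which are not C*-superrigid.
\end{rmk}

\section{Spirals}\label{Spirals}

The space $X$ may already contain every compact metrisable space, so the mere presence of $F$ in $\wt X$ does not distinguish the two. What does distinguish them is that $F$ is a retract of $\wt X$. Our argument is a variant of the one Waraszkiewicz used for his spirals \cite{War}.

Give $\mathbb{R}\times\mathbb{C}^2$ the maximum norm. For $\lambda\in\mathbb{R}$ and $t\geq0$, let $\gamma_\lambda(t)=(e^{-t},e^{it},e^{i\lambda t})$ and define
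\begin{align*}
\tag{Spiral}\Sigma_\lambda&=\gamma_\lambda([0,\infty))\cup(\{0\}\times\mathbb{T}^2),\\
\tag{Cone}F_\lambda&=\{rw:0\leq r\leq1\text{ and }w\in\Sigma_\lambda\}.
\end{align*}
So $\Sigma_\lambda$ is a compact subset of the unit sphere, and $F_\lambda$ is compact and contractible.

\begin{lm}\label{Apart}
If $f:F_\lambda\to F_\mu$ is continuous and moves every point by less than $1/4$ then $\lambda=\mu$.
\end{lm}

\begin{proof}
The map $f'(w)=f(w)/\|f(w)\|$ takes $\Sigma_\lambda$ to $\Sigma_\mu$ and moves points by less than $1/2$. So the path $f'\circ\gamma_\lambda$ starts on the ray $\gamma_\mu([0,\infty))$. It stays there, for otherwise a continuous argument of its second coordinate would tend to infinity in finite time. Thus $f'(\gamma_\lambda(t))=\gamma_\mu(\tau(t))$ for some continuous $\tau$. Both $e^{i(\tau(t)-t)}$ and $e^{i(\mu\tau(t)-\lambda t)}$ stay within $1/2$ of $1$. By continuity, $\tau(t)-t$ and $\mu\tau(t)-\lambda t$ are bounded. Hence so is $(\mu-\lambda)t$.
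\end{proof}

For any space $Y$, let $\mathcal{R}(Y)$ be the set of $\lambda\in\mathbb{R}$ such that $F_\lambda$ is homeomorphic to a retract of an open subset of $Y$.

\begin{prp}\label{Countable}
If $Y$ is second countable, locally compact and Hausdorff then $\mathcal{R}(Y)$ is countable.
\end{prp}

\begin{proof}
Fix a countable basis of relatively compact open sets, and let $\mathcal{K}$ be the countable family of finite unions of their closures. For $\lambda\in\mathcal{R}(Y)$, there are $K_\lambda\in\mathcal{K}$ and continuous maps $\iota_\lambda:F_\lambda\to K_\lambda$ and $\rho_\lambda:K_\lambda\to F_\lambda$ with $\rho_\lambda\circ\iota_\lambda=\mathrm{id}$. If $K_\lambda=K_\mu$ and $\|\rho_\lambda-\rho_\mu\|_\infty<1/4$ then Lemma \ref{Apart}, applied to $\rho_\mu\circ\iota_\lambda$, gives $\lambda=\mu$. As $C(K,\mathbb{R}\times\mathbb{C}^2)$ is separable, each $K\in\mathcal{K}$ equals $K_\lambda$ for only countably many $\lambda$.
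\end{proof}

\begin{prp}\label{Local}
If $G$ and $G'$ are equivalent groupoids, with unit spaces $X$ and $X'$, then $\mathcal{R}(X)=\mathcal{R}(X')$.
\end{prp}

\begin{proof}
Suppose $U\subseteq X$ is open and $\iota:F_\lambda\to U$ and $\rho:U\to F_\lambda$ are continuous with $\rho\circ\iota=\mathrm{id}$. The anchor maps of an equivalence of \'etale groupoids are surjective local homeomorphisms. So some open neighbourhood $U'\subseteq U$ of $\iota(0)$ is homeomorphic to an open subset of $X'$. Take $0<\eta\leq1$ with $\iota(\eta F_\lambda)\subseteq U'$. The map $w\mapsto\iota(\eta w)$ from $F_\lambda$ to $U'$ has the left inverse $x\mapsto\rho(x)/\max(\eta,\|\rho(x)\|)$. Thus $\mathcal{R}(X)\subseteq\mathcal{R}(X')$, and the result follows by symmetry.
\end{proof}

\section{Cartan Subalgebras}\label{Cartan}

\begin{thm}\label{Many}
Let $G$ be an effective groupoid with a free recurrent unit, and let $L$ be a Fell line bundle over $G$. Then $G$ has continuum many pairwise inequivalent blow-ups $\wt G$, with pairwise non-homeomorphic unit spaces, such that
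\[C^*_r(\wt G,\wt L)\cong C^*_r(G,L).\]
They are all effective, and they are principal or minimal whenever $G$ is.
\end{thm}

\begin{proof}
For each $\lambda\in\mathbb{R}$, apply Theorem \ref{BlowupTheorem} with $F=F_\lambda$, and let $X_\lambda$ be the unit space of the resulting blow-up. By Proposition \ref{Topology}(1), $\lambda\in\mathcal{R}(X_\lambda)$. The sets $\mathcal{R}(X_\lambda)$ thus cover $\mathbb{R}$. Each is countable, by Proposition \ref{Countable}, so continuum many of them are distinct. Finally, $\mathcal{R}$ is a homeomorphism invariant and, by Proposition \ref{Local}, an equivalence invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By \eqref{Renault}, $A\cong C^*_r(G,L)$ for some effective $G$. By Proposition \ref{Recurrence}, $G$ has a free recurrent unit. For each blow-up in Theorem \ref{Many}, $C_0(\wt X)$ is a Cartan subalgebra of $C^*_r(\wt G,\wt L)\cong A$, by \eqref{Renault} again.
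\end{proof}

A simple C*-algebra of type I is the algebra of compact operators on some Hilbert space. This gives the following.

\begin{cor}
Let $A$ be a simple separable C*-algebra which is not isomorphic to the compact operators on any Hilbert space. Then either $A$ has no Cartan subalgebra, or it has continuum many which are pairwise non-conjugate under $\mathrm{Aut}(A)$.
\end{cor}

\begin{cor}\label{Actions}
Let a countably infinite group $\Gamma$ act minimally and topologically freely on a compact metrisable space $X$. Then $\Gamma$ acts minimally and topologically freely on continuum many pairwise non-homeomorphic compact metrisable spaces $Y$ with
\[C(Y)\rtimes_r\Gamma\cong C(X)\rtimes_r\Gamma.\]
If the action on $X$ is free then so are these actions.
\end{cor}

\begin{proof}
The space $X$ is infinite, so it has no isolated points, by minimality and compactness. Thus every free unit of $\Gamma\ltimes X$ is recurrent. Any blow-up of $\Gamma\ltimes X$ is the transformation groupoid $\Gamma\ltimes\wt X$, and $\wt X$ is compact because $p$ is proper. Now apply Theorem \ref{Many} with $L$ trivial.
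\end{proof}

In particular, the reduced crossed product never determines such an action up to continuous orbit equivalence, even among actions of the same group. This is consistent with the rigidity theorems of \cite{OP,PV,Ioa}, since an infinite orbit is null for every invariant probability measure.

\section{Ample Groupoids}

A blow-up with connected fibres is not ample, unless the fibres are points. To stay among ample groupoids, we use Theorem \ref{Absorb} in a different way. Recall that a principal groupoid on the Cantor set is \emph{AF} if it is an increasing union of compact open subgroupoids containing the unit space. The construction below adjoins a partial homeomorphism which is given locally by $G$ except at one point, much as in the strong orbit equivalence of \cite{GPS}.

\begin{thm}\label{Ample}
Let $G$ be a principal groupoid on the Cantor set which is not AF. Then there are continuum many pairwise non-isomorphic principal groupoids $G'$ on the Cantor set with
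\[C^*_r(G')\cong C^*_r(G).\]
They are minimal whenever $G$ is.
\end{thm}

\begin{proof}
\emph{Choosing two orbits.} As $G$ is not AF, there is a compact open $K=K^{-1}\supseteq X$ such that the subgroupoid $\langle K\rangle=\bigcup_nK^n$ is not compact. The compact sets $\sr(K^{n+1}\setminus K^n)$ are then non-empty and decreasing. Their intersection is the set of units with infinite $\langle K\rangle$-orbit. Let $M$ be a minimal non-empty closed $\langle K\rangle$-invariant subset of it. If $M$ had an isolated point then, by minimality, $M$ would be the orbit of that point, and so compact, discrete and infinite. Thus $M$ is uncountable, and we can choose $x_0,y\in M$ in different $G$-orbits. Assumption \ref{Standing} then holds, with $L$ trivial and
\[X_0=X\setminus([x_0]\cup[y]).\]

The $\langle K\rangle$-orbit of $y$ is dense in $M$. So there are arrows $h_j\in K^{l_j}\setminus K^{l_j-1}$ with source $y$, where $l_1<l_2<\cdots$, such that $\rg(h_j)\to x_0$. After discarding finitely many of them, we can choose compact open bisections $D_j\subseteq K^{l_j}\setminus K^{l_j-1}$ containing $h_j$ whose sources $V_j$ and ranges $R_j$ satisfy the following:
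\begin{enumerate}
\item $V_1\supsetneq V_2\supsetneq\cdots$, with $\bigcap_jV_j=\{y\}$ and $x_0\notin V_1$;
\item the $R_j$ are disjoint from each other and from $V_1\cup\{x_0\}$; and
\item every neighbourhood of $x_0$ contains all but finitely many $R_j$.
\end{enumerate}
Let $C_j=D_j(V_j\setminus V_{j+1})$ and $O=\bigcup_j\rg(C_j)$. The partial sums $v_J=\sum_{j\leq J}1_{C_j}\in C_c(G)$ converge strongly on $H$ to a partial isometry $v$ with
\[v^*v=1_{V_1}\qquad\text{and}\qquad vv^*=1_O.\]

\emph{The set $S=\{v,v^*\}$ is removable.} Each $z\in Z\setminus\{x_0\}$ has a neighbourhood $U$ meeting only finitely many $V_j$ and $R_j$. So $v1_U=v_J1_U$ and $1_Uv=1_Uv_J$ for large $J$. Each $v_J$ is tame along $Z$, and the row and column of the contraction $\hat v_J$ at $x_0$ vanish. It follows that $v$ is tame along $Z\setminus\{x_0\}$, with $\hat v$ the entrywise limit of the $\hat v_J$.

Given an open $W\ni x_0$, take $J$ such that $R_j\subseteq W$ for all $j\geq J$. The partial isometries $v'=v-v_J$ and $w=1_{D_JV_{J+1}}$ both have initial projection $1_{V_{J+1}}$, and $w^*v=0$. So
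\[q=\tfrac12(v'-w)(v'-w)^*\in A[S]\]
is a projection below $1_W$, and we have $(1-2q)v'=w$, $qv_J=0$ and $vq=0$. Taking $c=\pi q$, we get $e^{ic}=1-2q$ and hence
\[e^{ic}ve^{-ic}=v_J+w\in A.\]
Thus $S$ is removable, and $A[S]\cong A$ by Theorem \ref{Absorb}.

\emph{The new groupoid.} The map $\omega=1_O:X\setminus\{x_0\}\to\{0,1\}$ is continuous and takes both values on each $R_j$. So it satisfies Assumption \ref{Omega}, and we can form the blow-up $\wt G$. Its unit space $\wt X$ is compact and has a clopen basis, by \eqref{Basic}. It has no isolated points, by Proposition \ref{Topology}(2), so it is a Cantor set. Define
\[\theta:p^{-1}(V_1)\to\wt\omega^{-1}(1)\]
by $\theta(y)=(x_0,1)$ and by $\theta(\zeta)=C_j\cdot\zeta$ when $p(\zeta)\in V_j\setminus V_{j+1}$. This is a bijection of compact open sets. It is continuous away from $y$, and also at $y$ by (3). So $\theta$ is a homeomorphism.

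Let $G'$ be the groupoid of germs of the pseudogroup generated by $\theta$ and the compact open bisections of $\wt G$. It is second countable and \'etale and contains $\wt G$ as an open subgroupoid, so it is minimal if $G$ is. All germs of $\theta$ lie in $\wt G$, except for the germ $\vartheta$ at $y$. As $\wt G$ is principal and $\vartheta$ joins two different $\wt G$-orbits,
\[G'=\wt G\sqcup\wt G\vartheta\wt G\sqcup\wt G\vartheta^{-1}\wt G\]
and $G'$ is principal. In particular, $G'$ is Hausdorff.

For $x\in X_0$ we have $G'_x=G_x$, so $C^*_r(G')$ acts faithfully on $H$. The characteristic function of the bisection $\Theta$ of germs of $\theta$ acts as $v$. Since $\wt G$ and $\Theta$ generate $G'$, the algebra $C^*_r(G')$ is generated by $C^*_r(\wt G)$ and $v$. As $\omega=vv^*$, Proposition \ref{Generated} now gives
\[C^*_r(G')=A[S]\cong C^*_r(G).\]

\emph{Counting.} For compact open subsets $P$ and $Q$ of a groupoid, let
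\[N(P,Q)=\{n\geq1:Q\cap P^n\not\subseteq P^{n-1}\},\]
where $P^0$ is the unit space. By second countability, only countably many sets of this form arise from any one isomorphism class of groupoids. In $G'$ we have
\[N(K\ltimes\wt X,\Theta)=\{l_j:j\geq1\}.\]
Conditions (1)--(3) pass to subsequences of $(D_j)$, so the construction realises each of the continuum many infinite subsets of $\{l_j:j\geq1\}$ in this way. It therefore produces continuum many isomorphism classes.
\end{proof}

Theorem \ref{Ample} applies to every free action on the Cantor set of a countable group which is not locally finite. This includes the free profinite actions of free groups considered in \cite{OP}. We have not settled the corresponding question for AF groupoids, although Theorem \ref{Many} covers them when there is a recurrent unit and arbitrary unit spaces are allowed. For the CAR algebra, Kopsacheilis and Winter \cite{KW} found countably many pairwise non-conjugate diagonals with Cantor spectrum, starting from a free action of a group containing the infinite dihedral group. Applying Theorem \ref{Ample} to that action raises the number to continuum many.

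\end{document}
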